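\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{summary}[theorem]{Summary}
\numberwithin{equation}{section}

\def\KK{{\mathbb K}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\conv{{\rm conv}}
\def\area{{\rm area}}
\def\red{{\rm red}}

\title{Log del Pezzo surfaces of maximal Picard number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the maximal Picard number of a $1/k$-log canonical
del Pezzo surface for all sufficiently large real $k$.
It equals $2\lfloor 2k \rfloor$, and the surfaces attaining it
form a single explicit family.
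The main step is to show that Picard number above
$(13/4+o(1))k$ forces a non-trivial torus action.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{del Pezzo surface} is a normal projective surface $X$ with
ample anticanonical divisor; our ground field $\KK$ is algebraically
closed of characteristic zero.
Given a real number $k \ge 1$, one calls $X$ \emph{$1/k$-log canonical}
if all its log discrepancies are at least $1/k$.
By Alexeev's theorem~\cite{Al}, these surfaces are bounded for
fixed~$k$. This raises the problem of finding the maxima of their two
basic invariants, the degree $K_X^2$ and the Picard number $\rho(X)$.

For the degree, the problem was solved by Jiang~\cite{Ji}.
For the Picard number, Alexeev and Mori~\cite{AlMo} obtained a bound of
order $k^5$, which also holds for the minimal resolution.
The best bound we know of in the literature is of order $k^3$.
It is due to Bie~\cite{Bi}, who treats smooth rational log
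Calabi--Yau pairs and shows that the exponent is optimal for them.
In the other direction, H\"attig, Hausen and
Springer~\cite[Sec.~12]{HaHaSp} exhibit for integral $k$ surfaces with
a $\KK^*$-action and $\rho(X)=4k$. Their classification shows that for
$k=1,2,3$ no surface with torus action does better.

In the present article we determine the exact maximum for all large
$k$, without any assumption on the automorphism group.
Given $N \ge 2$ and pairwise distinct $t_1,\ldots,t_{2N} \in \PP_1$,
blow up $\PP_1 \times \PP_1$ in
\[
(t_1,0), \ldots, (t_N,0), \qquad (t_{N+1},\infty), \ldots, (t_{2N},\infty).
\]
Contracting the strict transforms of $\PP_1 \times \{0\}$ and
$\PP_1 \times \{\infty\}$ gives a surface $X_N(t)$.
For even $N$, these are the examples of~\cite{HaHaSp} just mentioned.

\begin{theorem}
\label{thm:max}
There is a constant $k_0$ such that for every real $k \ge k_0$ and
every $1/k$-log canonical del Pezzo surface $X$ we have
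\[
\rho(X) \ \le \ 2 \lfloor 2k \rfloor .
\]
Equality holds if and only if $X$ is isomorphic to some $X_N(t)$ with
$N = \lfloor 2k \rfloor$.
\end{theorem}

In particular, the maximal Picard number is $4k+O(1)$ on the whole
range $k \ge 1$. All the extremal surfaces carry a $\KK^*$-action.
Our second result shows that such an action is already forced well
below the maximum.

\begin{theorem}
\label{thm:action}
There is a constant $C$ such that, for all $k \ge 1$, every
$1/k$-log canonical del Pezzo surface $X$ with
\[
\rho(X) \ > \ \frac{13}{4}\,k + C k^{5/6}
\]
admits a non-trivial $\KK^*$-action.
\end{theorem}

Some threshold is needed in Theorem~\ref{thm:max}, as the smooth del
Pezzo surfaces of degree one violate the bound for $k < 5/2$.
Our proof is effective, but the resulting $k_0$ is large and we do not
compute it. We leave open whether $k_0 = 5/2$ works.
Nor do we claim that the factor $13/4$ is optimal.

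We outline the proof. In Section~\ref{sec:conic}, we choose a conic
bundle of minimal anticanonical degree on the minimal resolution.
Then $\rho(X)$ is essentially the number of $(-1)$-curves in the
singular fibers minus the number of these fibers.
Section~\ref{sec:tree} encodes each singular fiber by a metric tree
and assigns convex polygons to suitable paths in this tree.
The global ingredient is Proposition~\ref{prop:global}, which bounds
the number of singular fibers together with their sizes.
The local one is Proposition~\ref{prop:deep}, which bounds the number
of $(-1)$-curves in a very singular fiber by counting vertices of a
lattice-free polygon. Section~\ref{sec:proofs} combines the two.

Several of the tools have precursors.
Contracting to a Hirzebruch surface and following multiplicities is the
approach of~\cite{AlMo,Ji}.
The metric on the tree and the function $\varphi$ on it belong to the
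theory of weight functions on curves; see~\cite{BaNi}.
For non-toric $\KK^*$-surfaces, the bound $4k$ on the number of critical
fibers is proven in~\cite[Sec.~9]{HaHaSp}, and our polygons play the
role that the arms of the anticanonical complex have there.

\tableofcontents

\section{Conic bundles on the minimal resolution}
\label{sec:conic}

We fix the setting, check the examples and choose the conic bundle used
in the rest of the article.
All constants implicit in $O(\,\cdot\,)$ are absolute, and
``$k$ large'' means that $k$ exceeds an absolute constant.

\begin{summary}
\label{sum:basics}
Let $X$ be a $1/k$-log canonical del Pezzo surface with $\rho(X) \ge 2$
and let $\pi \colon Y \to X$ be its minimal resolution.
Then $Y$ is rational, $H := -\pi^*K_X$ is nef and big, and
\[
K_Y + \Delta + H \ \equiv \ 0,
\qquad
\Delta \ = \ \sum (1-a_E)E,
\qquad
\frac{1}{k} \le a_E \le 1 .
\]
Here $a_E$ is the log discrepancy of the curve $E \subseteq Y$.
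By an \emph{exceptional curve} we always mean one contracted by $\pi$.
A non-exceptional curve $E$ has $a_E=1$, $H \cdot E > 0$ and
$K_Y \cdot E<0$. Thus, if $E^2<0$, it is a $(-1)$-curve.
An exceptional curve $E$ is smooth and rational with $E^2 \le -2$ and
$H \cdot E = 0$, and adjunction gives
\begin{equation}
\label{eq:adj}
-a_E E^2 \ = \ 2 - \sum_{E' \ne E} (1-a_{E'})\, E' \cdot E .
\end{equation}
In particular, $E^2 \ge -\lfloor 2k \rfloor$, and $E^2 \le -3$ implies
$a_E \le 2/3$.
\end{summary}

\begin{example}
\label{ex:XN}
For $X = X_N(t)$, the exceptional curves are two disjoint sections
$S_1,S_2$ of the first projection, both of self intersection $-N$ and
log discrepancy $2/N$. With a general fiber $F$, we have
\[
-K_Y \ \equiv \ 2F+S_1+S_2,
\qquad
-\pi^*K_X \ \equiv \ 2F + \frac{2}{N}(S_1+S_2).
\]
The second class has square $8/N$ and is positive on every curve other
than $S_1,S_2$. Hence $X_N(t)$ is a $2/N$-log canonical del Pezzo
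surface. Its Picard number is $2N$.
\end{example}

\begin{construction}
\label{constr:conic}
Among all morphisms $Y \to \PP_1$ with general fiber $F \cong \PP_1$,
fix one for which $\tau := H \cdot F > 0$ is minimal.
Let $S_1,\ldots,S_h$ be the exceptional curves not contained in a fiber
and set
\[
s_j := a_{S_j}, \qquad b_j := 1-s_j, \qquad d_j := S_j \cdot F,
\qquad B := H + \sum b_jS_j .
\]
Then $B \cdot F = \tau + \sum b_jd_j = 2$.
Let $\Gamma_1,\ldots,\Gamma_r$ be the singular fibers and $c_i$ the
number of $(-1)$-curves in $\Gamma_i$. All other components of
$\Gamma_i$ are exceptional, so
\begin{equation}
\label{eq:rho}
\rho(X) \ = \ 2 - h + \sum_{i=1}^r (c_i-1).
\end{equation}
We write $m_E$ for the multiplicity of a component $E$ in its fiber.
\end{construction}

Contracting $(-1)$-curves in fibers leads to a Hirzebruch surface $T$.
Let $p$ run through the blown up points, including the infinitely near
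ones, and let $e_p$ be the total transform on $Y$ of the curve
over~$p$. Omitting pull backs, we write
\[
H \ = \ H_T - \sum \nu_p e_p,
\qquad
K_Y \ = \ K_T + \sum e_p,
\qquad
\nu \ := \ \max_p \nu_p,
\]
with $\nu := 0$ if $Y=T$. Since $H$ is nef, we have $\nu_p \ge 0$, and
$\nu_{p'} \le \nu_p$ if $p'$ lies over~$p$.

\begin{proposition}
\label{prop:model}
We can choose $Y \to T$ such that $\nu \le \tau/2$ and
$H_T^2 \ge \tau^2+2\tau\nu$.
Moreover, in each $\Gamma_i$ at most $14$ components meet
$S_1 \cup \ldots \cup S_h$, and these have multiplicity at most $128$.
\end{proposition}

\begin{proof}
As $-K \cdot F = 2$, the multiplicities of the $(-1)$-curves in a
singular fiber add up to at least two. So at each step we can contract
one on which the push forward of $H$ has degree at most $\tau/2$.
This gives $\nu \le \tau/2$.

Let $\Sigma \subseteq T$ be a section with $\Sigma^2=-n \le 0$ and set
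$\mu := H_T \cdot \Sigma \ge 0$. Then
\[
H_T^2 = n\tau^2+2\tau\mu = 2\tau^2+2\tau\gamma,
\qquad
H_T + \frac{\tau}{2}K_T \equiv \gamma F,
\qquad
\gamma := \mu + \frac{n-2}{2}\,\tau .
\]
For $n=0$, minimality of $\tau$ gives $\mu \ge \tau$.
Thus either $\gamma \ge 0$, or $n=1$ and $\mu < \tau/2$.

Let $\gamma \ge 0$. Then $H_T^2 \ge 2\tau^2 \ge \tau^2+2\tau\nu$.
Suppose that some $S_j$ is a $(-2)$-curve. It has intersection number
zero with
\[
H + \frac{\tau}{2}K_Y \ \equiv \ \gamma F + \sum \Bigl(\frac{\tau}{2}-\nu_p\Bigr)e_p .
\]
Hence $\gamma=0$, and $S_j$ passes only through points $p$ with
$\nu_p=\tau/2$. Because of $0 < H^2 = 2\tau^2-\sum\nu_p^2$, there are
at most seven such points, and we may blow them up first.
So the $(-2)$-curves among the $S_j$ together meet at most eight
components of each fiber, of multiplicity at most $2^7$.

Let $n=1$ and $\mu<\tau/2$. Contracting $\Sigma$ gives $\PP_2$, where
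$H$ has degree $\tau+\mu$. For $p \in \Sigma$ we have $\nu_p \le \mu$,
as $H$ is nef. For $p \in T \setminus \Sigma$, the lines through $p$
define a conic bundle on $Y$ of $H$-degree $\tau+\mu-\nu_p$, and again
$\nu_p \le \mu$. Hence $\nu \le \mu$, which gives the estimate for
$H_T^2$. With $\eta := (\tau+\mu)/3 > \mu$, we have
\[
H + \eta K_Y \ \equiv \ (\eta-\mu)\Sigma + \sum (\eta-\nu_p)e_p .
\]
Thus a $(-2)$-curve $S_j$ other than the strict transform of $\Sigma$
would be the pull back of a plane curve, which is absurd.
So at most one $S_j$ is a $(-2)$-curve, and it is a section.

In both cases the remaining $S_j$ have $b_j \ge 1/3$, so their degrees
$d_j$ add up to at most six. The second assertion follows.
\end{proof}

From now on, $Y \to T$ is as in Proposition~\ref{prop:model}.

\section{The tree of a singular fiber}
\label{sec:tree}

We turn the log discrepancies along a singular fiber into a piecewise
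linear function on a metric tree. Along suitable paths, this function
describes a convex polygon.

\begin{construction}
\label{constr:tree}
The dual graph of a singular fiber $\Gamma$ is a tree. We give the edge
$e$ joining $E$ and $E'$ the length $\ell(e) := 1/(m_Em_{E'})$.
For an oriented edge $e=(E,E')$, let $\Gamma(e)$ be the set of vertices
lying on the side of $E'$. For a rational divisor $D$ on $Y$, set
\[
D(e) \ := \ \sum_{C \in \Gamma(e)} m_C\, D \cdot C .
\]
Reversing $e$ replaces $D(e)$ with $D \cdot F - D(e)$.
Note that $0 \le B(e) \le 2$, and that $B(e)$ does not increase along
an oriented path. Define
\[
L := -K_Y - \sum_{i=1}^r \Gamma_i^{\red} + (r-2)F,
\qquad
\kappa(e) := L(e),
\qquad
\varphi(E) := \frac{a_E}{m_E}.
\]
We extend $\varphi$ affinely over the edges and write $\sigma(e)$ for
its slope along $e$.

The \emph{base} of $\Gamma$ is the strict transform of the fiber
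of~$T$. An edge is \emph{positive} if it points away from the base.
A blow up in $Y \to T$ is \emph{nodal} if its center lies on two fiber
components and \emph{free} otherwise. A positive edge $e=(E,E')$ is
\emph{free} if $\kappa(e)=m_E$.
\end{construction}

\begin{lemma}
\label{lem:tree}
The following statements hold for the positive edges.
\begin{enumerate}
\item[(i)]
For $e=(E,E')$, we have $\kappa(e)=\gcd(m_E,m_{E'})$, and this number
divides all multiplicities in $\Gamma(e)$.
\item[(ii)]
The free edges $e$ starting at $E$ correspond to the free blow ups with
center on $E$, and $\Gamma(e)$ consists of the curves over the center.
All edges at the base are free.
Let $e_0$ end at $E$. If $m_E=\kappa(e_0)$, then all edges starting at
$E$ are free. Otherwise exactly one of them is not, and it has
$\kappa=\kappa(e_0)$.
\item[(iii)]
Summing over the positive edges of all singular fibers, we have
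\[
L^2 + \sum \ell(e)\kappa(e)^2 = 0,
\qquad
H^2 + \sum \ell(e)H(e)^2 = H_T^2 .
\]
\item[(iv)]
The path from the base to a vertex of multiplicity one has integral
length~$j$, and along this path $\sum \ell(e)H(e) \le j\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a single blow up, and replace a divisor $D$ by its pull back
minus $\xi$ times the new curve. A free blow up on a component of
multiplicity $m$ attaches a vertex of multiplicity $m$ by an edge of
length $1/m^2$ and $D$-value $m\xi$.
A nodal blow up at $e=(E,E')$, with multiplicities $m,m'$, inserts a
vertex of multiplicity $m+m'$. It splits $e$ into two edges with
lengths and $D$-values
\[
\frac{1}{m(m+m')}, \quad D(e)+m\xi
\qquad\text{and}\qquad
\frac{1}{m'(m+m')}, \quad D(e)-m'\xi .
\]
All other values are unchanged. In both cases
$D^2+\sum\ell(e)D(e)^2$ is preserved. Moreover, $\ell(e)$ and
$\ell(e)D(e)$ are additive under the splitting.

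On $T$ we have $L=-K_T-2F$ and $L^2=0$. For $D=L$, we have $\xi=1$ at
free and $\xi=0$ at nodal blow ups. Now (i), (ii) and (iii) follow by
induction. A vertex of multiplicity one arises from the base by $j$
successive free blow ups, each contributing length one and some $\nu_p$
to the sum in~(iv).
\end{proof}

The edges with $\kappa=1$ form a subtree containing the base, the
\emph{core}. Since $L \cdot F=2$, they have $\kappa=1$ in both
orientations. A core vertex of multiplicity greater than one lies on
exactly two core edges, and all its other edges are free. Hence the ends
of a maximal core path have multiplicity one.
The first blow up shows that the core has diameter at least one.

\begin{lemma}
\label{lem:slope}
Set $V := \sum a_EE$, summed over all components of singular fibers.
Then $B \equiv L+V-(r-2)F$, and every oriented edge satisfies
\[
V(e) \ = \ -\sigma(e),
\qquad\qquad
\sigma(e) \ = \ \kappa(e)-B(e).
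\]
\end{lemma}

\begin{proof}
The first relation restates $K_Y+\Delta+H \equiv 0$.
For a component $C$ of $\Gamma$, the number
$m_C\, V \cdot C = m_C\,(V-\varphi(C)\Gamma)\cdot C$ is the sum of the
slopes of $\varphi$ along all edges leaving $C$.
Summing over $C \in \Gamma(e)$ gives $V(e)=-\sigma(e)$, and the last
formula follows.
\end{proof}

\begin{construction}
\label{constr:root}
Choose a vertex of the core of $\Gamma_i$ at which $\varphi$ is minimal
on the core. We call it the \emph{root} and denote the minimum by
$\varphi_i$. An edge is \emph{rising} if it points away from the root.
Outside the core, rising and positive mean the same. So a rising edge
$e$ has $\kappa(e) \ge 1$, and $\kappa(e)$ divides all multiplicities in
$\Gamma(e)$.

Every rising edge has $\sigma(e) \ge 0$. For $\kappa(e) \ge 2$, this
follows from $B(e) \le 2$. In the core, it holds at the root, and
$\sigma = 1-B$ does not decrease along paths.
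Consequently $\varphi_i \le \varphi \le 1$ on the whole tree.
\end{construction}

A path is \emph{straight} if it lies in the core, or if it consists of
positive edges with a common value of $\kappa$.

\begin{proposition}
\label{prop:polygon}
Let $E_1,\ldots,E_n$ be a straight path, $n \ge 2$, with multiplicities
$m_j$, log discrepancies $a_j$ and common value $\kappa$.
It has an arc length parameter $x$ such that, with $x_j$ the position
of $E_j$, the vectors
\[
v_j \ := \ \frac{m_j}{\kappa}\,(1,\kappa^2x_j)
\]
lie in $\ZZ^2$ and satisfy $\det(v_j,v_{j+1})=1$.
Let $\alpha$ be the positively homogeneous function on the cone
generated by the $v_j$ with $\alpha(1,\kappa^2x)=\kappa\varphi(x)$.
Then $P := \{\alpha \le 1\}$ is a convex polygon with the following
properties.
\begin{enumerate}
\item[(i)]
We have $\alpha \ge 1/k$ on the non-zero lattice points of the cone.
In particular, $k^{-1}P$ has no interior lattice point.
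\item[(ii)]
If $E_j$ is a $(-1)$-curve, then $v_j$ is a vertex of $P$.
\item[(iii)]
We have
$2\,\area(P) = \sum (x_{j+1}-x_j)/(\varphi(E_j)\varphi(E_{j+1}))$.
\end{enumerate}
\end{proposition}

\begin{proof}
The determinants equal one by the definition of the edge lengths.
Hence $v_{j-1}+v_{j+1}=q_jv_j$ with $q_j=(m_{j-1}+m_{j+1})/m_j$.
This is an integer. Indeed, this is clear for $m_j=\kappa$. Otherwise
the remaining edges at $E_j$ are free, so the remaining neighbors have
multiplicities divisible by $m_j$, and we use $\Gamma \cdot E_j=0$.
As $m_1/\kappa$ and $m_2/\kappa$ are coprime, we can choose $x_1$ with
$v_1,v_2 \in \ZZ^2$. Then all $v_j$ are integral.

By Lemma~\ref{lem:slope}, the slope of $\varphi$ increases at an inner
vertex $E_j$ by at least $m_jB \cdot E_j \ge H \cdot E_j$.
So $\alpha$ is convex, and it bends at each inner $(-1)$-curve.
It is linear between $v_j$ and $v_{j+1}$ with $\alpha(v_j)=a_j$.
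This gives~(ii) and~(iii). Every lattice point of the cone is a
non-negative integral combination of some $v_j,v_{j+1}$, which
gives~(i).
\end{proof}

We need the following bound only up to a constant factor; see~\cite{Ch}
for a sharp result of this kind.

\begin{corollary}
\label{cor:lower}
We have $\varphi_i \ge 1/(4k^2)$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:polygon} to a maximal core path through the
root. Then $x$ ranges over an interval with integral end points, and
$|\sigma| \le 1$. Let $x_0$ be the position of the root.
Dirichlet's theorem provides integers $1 \le m \le 2k$ and $d$ with
$|mx_0-d| \le 1/(2k)$. Then $d/m$ lies in the interval, and
\[
\frac1k \ \le \ \alpha(m,d) \ = \ m\,\varphi(d/m) \ \le \ m\varphi_i+\frac{1}{2k}.
\qedhere
\]
\end{proof}

\section{Bounding the number of singular fibers}
\label{sec:global}

We come to the global inequality. It involves the divisor and the
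numbers
\[
G := H+\sum_j \frac{b_j}{s_j}S_j,
\qquad
\Omega := 2+G \cdot F,
\qquad
M := 2-\sum_i(1-\varphi_i).
\]
From $\sum b_jd_j=2-\tau$ and $s_j \ge 1/k$, we infer
\begin{equation}
\label{eq:omega}
\Omega \ = \ 2+\tau+\sum_j \frac{b_jd_j}{s_j},
\qquad\qquad
\Omega+\tau k \ \le \ 2k+4 .
\end{equation}
By adjunction and the Hurwitz formula for $S_j \to \PP_1$, we have
\[
\delta_j \ := \ (S_j-L)\cdot S_j
\ = \ 2d_j-2-\sum_i(\Gamma_i-\Gamma_i^{\red})\cdot S_j \ \ge \ 0 .
\]
Thus the following is a sum of non-negative terms:
\[
Q \ := \ \sum_j \frac{b_j}{s_j}\,(B-b_jL)\cdot S_j
\ = \ \sum_j \frac{b_j}{s_j}\Bigl(b_j\delta_j+\sum_{j' \ne j}b_{j'}\,S_{j'}\cdot S_j\Bigr).
\]
Finally, for $\varphi_i \le \theta \le 1$, let $\Lambda_i(\theta)$ be
the diameter of the subset $\{\varphi \le \theta\}$ of the core
of~$\Gamma_i$. Recall that $\Lambda_i(1) \ge 1$.

\begin{proposition}
\label{prop:global}
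We have $M>0$, and the following statements hold.
\begin{enumerate}
\item[(i)]
For any choice of numbers $\varphi_i \le \theta_i \le 1$, we have
\[
Q+\sum_{i=1}^r \bigl(\Lambda_i(\theta_i)+(1-\theta_i)\Omega\bigr) \ \le \ 2\Omega .
\]
\item[(ii)]
If at most two of the roots have multiplicity greater than one, then
$M\Omega \ge \tau^2$.
\end{enumerate}
\end{proposition}

The positivity of $M$ is an instance of the positivity of the moduli
part in the canonical bundle formula; see~\cite{Ka}.
We need an exact expression for $M$. The weights $b_j/s_j$ that produce
it are those of Durbin's sampling scheme~\cite{Du}.
For divisors $D,D'$ on $Y$, set
\[
\langle D,D' \rangle \ := \ D \cdot D'+\sum \ell(e)D(e)D'(e).
\]
Here and in the next lemma, $e$ runs through the rising edges of all
singular fibers.

\begin{lemma}
\label{lem:identity}
With $w(e) := \kappa(e)B(e)-\sigma(e)G(e)$, we have
\[
M\Omega \ = \ H^2+Q+\sum \ell(e)w(e),
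\qquad\qquad
w(e) \ \ge \ H(e)^2 .
\]
\end{lemma}

\begin{proof}
For a component $C$ of $\Gamma_i$, the difference
$\varphi(C)-\varphi_i$ is the sum of $\ell(e)\sigma(e)$ over the rising
edges $e$ with $C \in \Gamma_i(e)$. Therefore
\[
V \cdot D \ = \ \sum_i \varphi_i\, D \cdot F+\sum \ell(e)\sigma(e)D(e).
\]
By Lemma~\ref{lem:slope}, this means
$\langle B,D \rangle = \langle L,D \rangle+M\,D \cdot F$ for all $D$.
Lemma~\ref{lem:tree}~(iii) says $\langle L,L \rangle=0$, and so
$\langle L,B \rangle=2M$. We conclude
\[
M\Omega \ = \ \langle B,G \rangle-\langle L,G-B \rangle,
\qquad\text{where}\quad
G-B \ = \ \sum_j \frac{b_j^2}{s_j}S_j .
\]
The intersection numbers on the right hand side add up to $H^2+Q$.
The edge $e$ contributes $\ell(e)$ times
\[
B(e)G(e)-\kappa(e)\bigl(G(e)-B(e)\bigr) \ = \ w(e).
\]
Expanding $G$ and $G-B$, we obtain
\[
w(e) \ = \ B(e)H(e)+\sum_j \frac{b_j}{s_j}\,S_j(e)\bigl(B(e)-b_j\kappa(e)\bigr).
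\]
If $S_j(e) \ne 0$, then $S_j(e) \ge \kappa(e)$ by divisibility, and thus
$B(e) \ge b_j\kappa(e)$. Together with $B(e) \ge H(e) \ge 0$, this gives
the estimate.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:global}]
Lemma~\ref{lem:identity} yields $M\Omega \ge \langle H,H \rangle>0$.

We prove~(i). A rising core edge has $w(e)=1-\sigma(e)(1+G(e))$.
Take a segment of length $\Lambda_i(\theta_i)$ in the core of $\Gamma_i$
with $\varphi \le \theta_i$ at both ends. Its point closest to the root
divides it into at most two rising segments. Along each of them
$\varphi$ grows by at most $\theta_i-\varphi_i$ and $G(e)$ does not
increase. The initial values of $G(e)$ add up to at most
$G \cdot F=\Omega-2$. Since $w \ge 0$ everywhere, we obtain
\[
\sum_{e \text{ in } \Gamma_i}\ell(e)w(e)
\ \ge \ \Lambda_i(\theta_i)-(\theta_i-\varphi_i)\Omega .
\]
Summing over $i$ and using Lemma~\ref{lem:identity} gives~(i).

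We prove~(ii). In a given singular fiber, extend the path from the base
to the root, if necessary, up to a vertex of multiplicity one.
Let $\omega(y)$ be the integral of $H(e)$ over its initial piece of
length $y$, in the positive orientation, and let $x$ be the distance
from the base to the root. Passing from the positive to the rising
orientation replaces $H(e)$ with $\tau-H(e)$ between base and root.
So it changes $\sum\ell(e)H(e)^2$ by
\[
-\tau\,(2\omega(x)-\tau x).
\]
The slopes of $\omega$ lie in $[0,\tau]$, and $\omega(j) \le j\nu$ for
integral $j$ by Lemma~\ref{lem:tree}~(iv). Recall that $2\nu \le \tau$.
If the root has multiplicity one, then $x$ is integral and
$2\omega(x)-\tau x \le 0$. In general, with $j \le x \le j+1$, we have
\[
2\omega(x)-\tau x \ \le \ \bigl(j\nu+\tau(x-j)\bigr)+(j+1)\nu-\tau x \ \le \ \nu .
\]
Now Lemma~\ref{lem:tree}~(iii) and Proposition~\ref{prop:model} give
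$\langle H,H \rangle \ge H_T^2-2\tau\nu \ge \tau^2$.
\end{proof}

\section{Counting the $(-1)$-curves in a fiber}
\label{sec:local}

The aim of this section is to bound the numbers $c_i$.
Set $\theta := k^{-3/4}$. We call the fiber $\Gamma_i$ \emph{deep} if
$\varphi_i \le \theta$.

\begin{proposition}
\label{prop:shallow}
We always have $c_i=O(1/\varphi_i)$. If $\varphi_i>2/3$, then all
components of $\Gamma_i$ have multiplicity one and $c_i \le 2$.
\end{proposition}

\begin{proposition}
\label{prop:deep}
Let $k$ be large and let $\Gamma_i$ be deep.
\begin{enumerate}
\item[(i)]
We have $c_i \le \tau k+\Lambda_i(\theta)+\frac54k+O(k^{5/6})$.
\item[(ii)]
Assume $\varphi_i \ge 1/(40k)$, $\Lambda_i(\theta) \le k^{1/2}$ and that
some $S_j$ has $d_j=1$ and $b_j \ge 1/3$.
Then $c_i \le \tau k+O(k^{5/6})$.
\end{enumerate}
\end{proposition}

We write $\Gamma=\Gamma_i$. The \emph{spine} of $\Gamma$ is the largest
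subtree containing the base all of whose free edges satisfy
$B(e)>\kappa(e)/2$.

\begin{lemma}
\label{lem:spine}
The spine is a single vertex or a union of at most eight straight
paths. With at most $14$ exceptions, the $(-1)$-curves $C$ of $\Gamma$
outside the spine satisfy $H \cdot C \ge \max(1/k,\varphi_i)$.
\end{lemma}

\begin{proof}
We use the positive orientation. A free edge of the spine has
$\kappa \le 3$. By Lemma~\ref{lem:tree}, every maximal path in the
spine starting at the base thus consists of at most two straight paths.
Such a maximal path is determined by its last free edge~$e$, since
afterwards it follows the unique non-free edges as long as they exist.

Suppose that the last free edge $e'$ of another maximal path lies
beyond~$e$. Then that path branches off by a free edge at a vertex
where a non-free edge starts. So $\kappa(e')$ is a proper multiple of
$\kappa(e)$. Consequently, the last free edges with $\kappa=1$ have
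disjoint sets $\Gamma(e)$, and so have those with $\kappa \in \{2,3\}$.
As $B \cdot F=2$, there are at most three of the first kind and one of
the second. This proves the first assertion.

Now let $e=(E,E')$ leave the spine. Then $e$ is free and
$B(e) \le \kappa(e)/2$. Hence $\sigma \ge \kappa/2$ holds on $e$ and on
all edges beyond it. For $C \in \Gamma(e)$, let $n(C)$ be $m_C$ times
the integral of $\kappa$ from $E$ to $C$, and set $n(E):=0$. Then
\[
1 \ \ge \ a_C \ = \ m_C\varphi(C) \ > \ n(C)/2 .
\]
By the formulae in the proof of Lemma~\ref{lem:tree}, a free blow up
raises $n$ by one and a nodal blow up adds the two values.
Thus $n=1$ on $\Gamma(e)$. So the initial free blow up is followed only
by nodal blow ups with center on $E$.
It follows that $\Gamma(e)$ is a chain, consisting of the $(-1)$-curve
$C=E'$ followed by $(-2)$-curves.

By Proposition~\ref{prop:model}, at most $14$ of these chains meet some
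$S_j$. For any other one, the $(-2)$-curves, if present, form the
exceptional locus of a Du Val point and do not occur in $\Delta$.
Hence $H \cdot C=1-\Delta \cdot C=a_E \ge \max(1/k,\varphi_i)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shallow}]
As $\tau \le 2$, there are at most $14+2/\varphi_i$ curves of self
intersection $-1$ outside the spine.
Every $(-1)$-curve of $\Gamma$ has multiplicity at most $1/\varphi_i$.
By Proposition~\ref{prop:polygon}~(ii), a straight path contains at most
two of any given multiplicity. This proves $c_i=O(1/\varphi_i)$.

If $\varphi_i>2/3$, then $\varphi(E) \le 1/m_E$ forces $m_E=1$
for all $E$. So a $(-1)$-curve $C$ has only one neighbor $E$, and
Lemma~\ref{lem:slope} for $e=(E,C)$ gives $B \cdot C=\varphi(E)>2/3$.
As $B \cdot F=2$, we obtain $c_i \le 2$.
\end{proof}

For deep fibers, we use two results from the geometry of numbers.

\begin{summary}
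\label{sum:geonum}
The following hold in $\RR^2$ with respect to the lattice $\ZZ^2$.
\begin{enumerate}
\item[(i)]
A convex lattice polygon of area $A$ has $O(A^{1/3})$ vertices;
see~\cite{An}. Hence any convex polygon of area $A$ has $O(1+A^{1/3})$
integral vertices.
\item[(ii)]
A convex body without interior lattice points, of area $A$ and lattice
width $w$, satisfies $A \le w^2/(2w-2)$ if $1<w \le 2$, and $A \le 3$ if
$w>2$; see~\cite[Thms.~2.1 and~2.2]{AvWa}.
Thus $A>3$ implies $w \le 1+2/A$.
\end{enumerate}
\end{summary}

\begin{lemma}
\label{lem:mainpath}
Let $k$ be large, let $\Gamma$ be deep and let $I$ be a maximal core
path through the root. Denote by $\tau'$ the sum of $m_E\,H \cdot E$
over the components of $\Gamma$ with $m_E \ge k^{1/3}$.
Then the number of $(-1)$-curves on $I$ is at most
\[
\tau'k+\Lambda_i(\theta)+\frac54k+O(k^{5/6}).
\]
\end{lemma}

\begin{proof}
We count the integral vertices of the polygon $P$ of $I$.
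Write $m$ for the first coordinate; it is positive on
$P \setminus \{0\}$.
By Summary~\ref{sum:geonum}~(i), we may assume $\area(P)>k^{5/2}$.
Applying~(ii) to $k^{-1}P$ gives a primitive integral linear form $u$
such that $u(P)=[u_-,u_+]$ has length at most $k':=k+2k^{1/2}$.
Let $g \in \ker(u)$ be a primitive vector with $m(g) \ge 0$. Let
$\chi(t)$ be the length of the chord $P \cap \{u=t\}$, measured in
multiples of $g$.

The function $\chi$ is concave. Its maximum is at least
$k^{5/2}/k' \ge k^{3/2}/2$, and $\chi(0) \le k$ by
Proposition~\ref{prop:polygon}~(i). Choose the sign of $u$ such that
the maximum is attained at a positive argument. Then concavity gives
$|u_-|=O(k^{1/2})$. With $t_0:=k^{3/4}$, there are thus only
$O(k^{3/4})$ integral vertices with $u \le t_0$.
We may assume $u_+>t_0$ and set $\beta := \chi(t_0)/t_0$.

\smallskip
\emph{Step 1. At most $\frac54k'+\beta+3$ integral vertices have
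$u>t_0$.}
Complete $u$ to lattice coordinates $(y,u)$. Over $[t_0,u_+]$, the
polygon lies between the graphs of a concave function $y_+$ and a convex
function $y_-$ of $u$. Let $n_\pm$ be the number of pairs of
consecutive integral vertices on the graph of $y_\pm$ whose
$u$-coordinates differ by one. The other pairs differ by at least two.
So this graph carries at most $1+(k'+n_\pm)/2$ integral vertices.

On the $n_+$ unit intervals, the mean slopes of $y_+$ are strictly
decreasing integers. Hence $y_+(u_+)$ lies at least $\binom{n_+}{2}$
below the right tangent to $y_+$ at $t_0$. The same argument applies to
$-y_-$. The right derivative of $\chi=y_+-y_-$ at $t_0$ is at
most~$\beta$. Therefore
\[
0 \ \le \ \chi(u_+) \ \le \ \beta k'-\binom{n_+}{2}-\binom{n_-}{2}.
\]
This gives $n_++n_- \le 2\sqrt{\beta k'}+2$. The claim follows from
$\sqrt{\beta k'} \le \beta+k'/4$.

\smallskip
\emph{Step 2. If $m(g)=0$, then $\beta \le \Lambda_i(\theta)$.}
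In this case $u=m$, and $\beta$ is the length of the interval
$\{\varphi \le 1/t_0\}$ in $I$. Note that $1/t_0=\theta$.

\smallskip
\emph{Step 3. If $m(g)>0$, then $\beta \le \tau'k+k^{1/4}$.}
We use the real coordinates $z:=m/m(g)$ and $u$. Let $z_+(t)$ be the
maximum of $z$ on $P \cap \{u=t\}$. Then $z_+$ is concave and
$z_+ \ge \chi$. So $P$ contains a point with $0<u<z$.
The two vectors $v_j$ belonging to the ends of $I$ have $z \le 1$ and
integral~$u$. Thus one of them has $u \le 0$.
Consequently $g$ lies in the cone over $P$, and
$0<z_+(0)=1/\alpha(g) \le k$.

Let $e=(E,E')$ be the edge of $I$ whose vectors $v,v'$ satisfy
$u(v)>0 \ge u(v')$. Let $\zeta$ be the right derivative of $z_+$ at
zero. It is positive, and
\[
\zeta \ \ge \ \frac{\chi(t_0)-k}{t_0} \ = \ \beta-k^{1/4}.
\]
Between $v$ and $v'$ we have $\alpha=(z-\zeta u)/z_+(0)$. On the vector
$(0,1)$, the form $z$ vanishes and $u$ takes a non-zero integral value.
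Hence $|\sigma(e)| \ge \zeta/k$.

The ray belonging to the root contains a point of $P$ with maximal $z$.
This point has $z \ge k^{3/2}/2$, and $0<u \le k'$ because $\zeta>0$.
So $e$ is rising. All vectors $v_j$ from the root up to $v$ have
$u \ge 1$ and $z/u \ge k^{3/2}/(2k')$. Thus the vertices of $I$ from the
root up to $E$ have multiplicity at least $k^{1/3}$.
In particular, a second rising core edge $e'$ starts at the root, in
the direction opposite to $e$. We obtain
\[
\sigma(e) \ \le \ \sigma(e)+\sigma(e') \ = \ 2-B(e)-B(e')
\ = \ \sum_{C \notin \Gamma(e) \cup \Gamma(e')} m_C\,B \cdot C .
\]
Each $C$ in this sum is one of the vertices just considered or lies
beyond a free edge starting at one of them. So $m_C \ge k^{1/3}>128$,
and Proposition~\ref{prop:model} gives $B \cdot C=H \cdot C$.
Hence $\zeta/k \le \sigma(e) \le \tau'$, which proves the claim and
the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:deep}]
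First consider the $(-1)$-curves outside the spine, apart from the $14$
exceptions of Lemma~\ref{lem:spine}. One of multiplicity less than
$k^{1/3}$ contributes at least $1/k$ to $\tau-\tau'$. Any other one
contributes at least $k^{-2/3}$ to $\tau' \le 2$. So their number is at
most
\begin{equation}
\label{eq:offspine}
(\tau-\tau')k+O(k^{2/3}).
\end{equation}

Call a rising edge \emph{flat} if $\sigma(e)<1/3$, that is,
$B(e)>\kappa(e)-1/3$. Divide each of the straight paths covering the
spine at its vertex closest to the root. On each of the resulting
rising paths, the non-flat edges form a final segment.
By Proposition~\ref{prop:polygon}~(iii) and Corollary~\ref{cor:lower},
the polygon of this segment has area at most
\[
\frac32\sum_j\Bigl(\frac{1}{\varphi(E_j)}-\frac{1}{\varphi(E_{j+1})}\Bigr)
\ \le \ \frac{3}{2\varphi_i} \ \le \ 6k^2 .
\]
By Summary~\ref{sum:geonum}~(i), these segments contain $O(k^{2/3})$
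curves of self intersection $-1$. It remains to count the $(-1)$-curves
lying on flat edges. Note that a flat edge has $\kappa \le 2$.

Assume that there is a flat edge $e$ with $\kappa(e)=2$, so that
$B(e)>5/3$. As $\sigma \ge 0$, all edges between the root and $e$ are
flat with $\kappa=2$. As $B \cdot F=2$, the flat edges form a single
rising straight path $J$. Its first edge is free, so the root has
multiplicity two and $\varphi_i \ge 1/(2k)$. The $(-1)$-curves on $J$
thus have even multiplicities not exceeding $2k$. After any inner
$(-1)$-curve, $\varphi$ increases strictly along $J$. So there are at
most $k+1$ of them, and~(i) follows.
Under the assumptions of~(ii) this case does not occur, because
$S_j(e)=0$ and hence $B(e) \le 2-b_j \le 5/3$.

Now let all flat edges lie in the core. Each has $2/3<B(e) \le 1$, and
all edges between it and the root are flat. Hence the flat edges lie on
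a maximal core path $I$ through the root.
Assertion~(i) follows from~\eqref{eq:offspine} and
Lemma~\ref{lem:mainpath}.
For~(ii), note that the $(-1)$-curves on $I$ with $\varphi>\theta$ have
multiplicity less than $k^{3/4}$, so there are $O(k^{3/4})$ of them.
The others lie on a subpath of length at most $\Lambda_i(\theta)$, whose
polygon has area at most $\Lambda_i(\theta)/(2\varphi_i^2)=O(k^{5/2})$.
By Summary~\ref{sum:geonum}~(i), their number is $O(k^{5/6})$.
\end{proof}

\section{Surfaces of large Picard number}
\label{sec:proofs}

We are ready to prove the main results. First we show that a deep fiber
keeps the Picard number well below $4k$. Then we describe the surfaces
of large Picard number without deep fibers.

Since $M>0$, at most six fibers have $\varphi_i \le 2/3$, and for large
$k$ the number $q$ of deep fibers is at most two. We number the deep
fibers first. Then~\eqref{eq:rho} and Proposition~\ref{prop:shallow}
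give
\begin{equation}
\label{eq:count}
\rho(X) \ \le \ r+\sum_{i=1}^q c_i+O(k^{3/4}).
\end{equation}

\begin{proposition}
\label{prop:withdeep}
Let $k$ be large. If there is a deep fiber, then
$\rho(X) \le \frac{13}{4}k+O(k^{5/6})$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:global}~(i) with $\theta_i=\theta$ for the
deep fibers and $\theta_i=1$ for the others. This gives
\[
r+\sum_{i=1}^q\Lambda_i(\theta) \ \le \ (2-q)\Omega+O(k^{1/4}).
\]
Together with~\eqref{eq:count} and Proposition~\ref{prop:deep}~(i), we
obtain
\[
\rho(X) \ \le \ (2-q)\Omega+q\Bigl(\tau+\frac54\Bigr)k+O(k^{5/6}).
\]
By~\eqref{eq:omega}, this settles the case $q=1$. It also settles the
case $q=2$, $\tau \le 3/8$.

Let $q=2$ and $\tau>3/8$. Then $r$, $\Lambda_1(\theta)$ and
$\Lambda_2(\theta)$ are $O(k^{1/4})$. From $M>0$ we get
$\varphi_i>1-2\theta$ for $i>2$, so the roots of these fibers have
multiplicity one. Proposition~\ref{prop:global}~(ii) yields
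\[
(\varphi_1+\varphi_2)\,\Omega \ \ge \ M\Omega \ \ge \ \tau^2 \ > \ \frac18 .
\]
As $\Omega \le 5k/2$, we may assume $\varphi_1 \ge 1/(40k)$.
Moreover $\Omega \ge k^{3/4}/16$, so by~\eqref{eq:omega} some $s_j$ is
$O(k^{-3/4})$. From $3/8<\tau \le 2-b_jd_j$ we infer $d_j=1$ and
$\tau k \le k+O(k^{1/4})$.
Now Proposition~\ref{prop:deep}~(ii) gives $c_1 \le k+O(k^{5/6})$, and
part~(i) gives $c_2 \le \frac94k+O(k^{5/6})$.
The assertion follows from~\eqref{eq:count}.
\end{proof}

\begin{proposition}
\label{prop:nodeep}
Let $k$ be large. Assume that there is no deep fiber and that
$\rho(X) \ge \frac{13}{4}k$. Then, after renumbering, the following
statements hold.
\begin{enumerate}
\item[(i)]
The curves $S_1,S_2$ are disjoint sections with $s_1,s_2 \le 2/k$.
\item[(ii)]
Each $\Gamma_i$ is a chain, equal to its core, whose two ends meet $S_1$
and $S_2$, respectively. Moreover,
$\sum_i\Lambda_i(1)=-S_1^2-S_2^2$.
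\item[(iii)]
The surface $X$ admits a non-trivial $\KK^*$-action.
\end{enumerate}
\end{proposition}

\begin{proof}
We show~(i). By~\eqref{eq:count}, we have $r \ge \frac{25}{8}k$.
Proposition~\ref{prop:global}~(i) with all $\theta_i=1$ gives
$r+Q \le 2\Omega$. The degrees $d_j$ of the curves with $s_j \le 1/4$
add up to at most two, and~\eqref{eq:omega} shows
\[
\frac{25}{16}k \ \le \ \Omega \ \le \ 12+\sum_{s_j \le 1/4}\frac{d_j}{s_j}.
\]
As $1/s_j \le k$, these curves are either one bisection or two
sections, and they satisfy $s_j \le 2/k$.

Suppose that we have a bisection $S_1$. Let $n$ be the number of fibers
in which it meets a component of multiplicity two. Then
$\delta_1=2-n$, and so
\[
Q \ \ge \ (2-n)\,b_1^2/s_1 \ \ge \ (2-n)(\Omega/2-8).
\]
These $n$ fibers have $\varphi_i \le 1/2$. Taking $\theta_i=1/2$ for
them and $\theta_i=1$ for the others in
Proposition~\ref{prop:global}~(i) gives $r \le \Omega+18 \le 2k+22$,
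a contradiction. So we have two sections $S_1,S_2$. If they meet, then
\[
Q \ \ge \ b_1b_2\Bigl(\frac{1}{s_1}+\frac{1}{s_2}\Bigr) \ \ge \ \Omega-20 .
\]
This gives $r \le \Omega+20$, again a contradiction.

We show~(ii) and~(iii). Contract each singular fiber onto its component
meeting~$S_1$. This gives another Hirzebruch surface $T'$, on which
$S_1$ and $S_2$ are still disjoint.
Lemma~\ref{lem:tree}~(i) and~(ii) hold for any such contraction, and we
now use the terms positive and free with respect to $T'$.

Let $e$ be a free edge starting at $E$ and suppose $S_2(e)=0$. As also
$S_1(e)=0$, we have $B(e) \le s_1+s_2 \le 4/k$. The curve $C$ created by
the corresponding free blow up has multiplicity $m=m_E$. The path from
$E$ to $C$ has length $1/m^2$ and $\kappa=m$. Thus
Lemma~\ref{lem:slope} gives
\[
1-a_E \ \ge \ a_C-a_E \ \ge \ \frac{m-B(e)}{m} \ \ge \ 1-\frac4k .
\]
This contradicts $a_E \ge \varphi_i>\theta$.

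So the center of every free blow up lies on $S_2$, and therefore on a
component of multiplicity one. It follows that each $\Gamma_i$ is a
chain as claimed, and its length $\Lambda_i(1)$ is the number of free
blow ups in it. Each of these lowers $S_2^2$ by one. The nodal centers
avoid both sections, and $S_1^2+S_2^2=0$ holds on $T'$.
This proves~(ii).

The fiberwise $\KK^*$-action on $T'$ fixing $S_1$ and $S_2$ lifts
to~$Y$, because every center is a point of $S_2$ or a node of a fiber
and thus a fixed point. The action preserves the exceptional curves and
descends to $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
Set $N=\lfloor 2k \rfloor$. By Example~\ref{ex:XN}, the surfaces
$X_N(t)$ are $1/k$-log canonical of Picard number $2N$.
Conversely, let $k$ be large and $\rho(X) \ge 2N>4k-2$.
By Proposition~\ref{prop:withdeep}, there is no deep fiber.
So Proposition~\ref{prop:nodeep} applies, and~\eqref{eq:count} gives
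$r \ge 4k-O(k^{3/4})$.

We claim that $\varphi_i>2/3$ for all $i$. Suppose $\varphi_i \le 2/3$.
If an end $E$ of the chain $\Gamma_i$ has $a_E \le 5/6$,
then~\eqref{eq:adj}, applied to $S_1$ and $S_2$, gives
\[
r \ \le \ -S_1^2-S_2^2 \ \le \ 4k-\frac{k}{6}.
\]
Otherwise $\varphi>5/6$ holds at both ends. An edge pointing towards
$S_1$ has $b_1 \le B(e) \le 2-b_2$, so $|\sigma| \le 2/k$ along the
chain. Hence $\Lambda_i(1) \ge k/6$, and
Proposition~\ref{prop:nodeep}~(ii) gives $r \le 4k-k/6+1$.
Both estimates are impossible for large~$k$, and the claim is proven.

Now Proposition~\ref{prop:shallow} gives $c_i \le 2$ for all $i$.
Using $h \ge 2$ in~\eqref{eq:rho}, we arrive at
\[
\rho(X) \ \le \ r \ \le \ \sum_{i=1}^r\Lambda_i(1)
\ = \ -S_1^2-S_2^2 \ \le \ 2N .
\]
Thus equality holds throughout. We obtain $h=2$, $r=2N$ and
$S_1^2=S_2^2=-N$. Each $\Gamma_i$ has length one and is reduced, so it
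consists of two $(-1)$-curves. Contract the component meeting $S_1$ in
$N$ of the fibers and the one meeting $S_2$ in the others. The result is
a Hirzebruch surface with two disjoint sections of self intersection
zero, that is, $\PP_1 \times \PP_1$. Hence $X \cong X_N(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:action}]
Propositions~\ref{prop:withdeep} and~\ref{prop:nodeep} give the
assertion for all $k \ge k_1$, with some constant $k_1 \ge k_0$.
For $k<k_1$, the surface $X$ is also $1/k_1$-log canonical, and
Theorem~\ref{thm:max} gives $\rho(X) \le 4k_1$.
So it suffices to take $C \ge 4k_1$ in addition.
\end{proof}

\end{document}
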